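\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Span}{span}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{Pencils containing many products of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_1,\dots,Q_k$ ($k\geq3$) be pairwise coprime products of complex linear forms which lie in a pencil or, more generally, form a multinet, and let $r$ be the dimension of the span of their factors. We prove that $(k-2)(r-2)\leq2$ and find all the cases of equality. It follows that the Hesse configuration is the only $4$-multinet of non-concurrent lines in the complex projective plane, as conjectured by Yuzvinsky. It also follows that the essential multinets in $\PP^3$ are the reflection arrangements of type $G(q,q,4)$, and that there are none in $\PP^4$. We extend these results from pencils to complete intersections of any height.
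\end{abstract}
\maketitle

\section{Introduction}
Yuzvinsky's conjecture (see \cite{Y09,Y12}) asserts that the twelve lines of the Hesse configuration form the only $4$-net, and even the only $4$-multinet, of non-concurrent lines in $\PP^2=\PP^2(\CC)$. By the work of Falk and Yuzvinsky \cite{FY}, this means that a pencil of plane curves of degree $d>1$ with irreducible general member, four of whose members are unions of lines, is the Hesse pencil of cubics. We prove the conjecture for all degrees and all multiplicities (Theorem \ref{hesse}). As a consequence, we determine the non-local components of dimension greater than two of the first resonance variety of any complex hyperplane arrangement.

The number of classes of a multinet was bounded by five in \cite{LY,PY}, and by four by Stipins \cite{St} (for nets) and Yuzvinsky \cite{Y09}. The conjecture was known for nets of degree at most $6$ \cite{DMWZ}, and for nets in which three of the classes realize a group \cite{BKN}. A proof for nets was announced in \cite{BK}; as far as we know that preprint was withdrawn, and we make no use of it.

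In \cite{PY}, Pereira and Yuzvinsky showed that there is no essential multinet in $\PP^n$ for $n\geq5$, and gave one family of examples in $\PP^3$. The existence of an example in $\PP^4$, and of further examples in $\PP^3$, remained open (see also \cite{BY}). We answer both questions in the negative (Theorems \ref{main} and \ref{tetra}). We then show that the two extremal configurations have no analogue for complete intersections of height greater than two (Theorem \ref{ci}).

The induction on the height in Theorem \ref{ci} follows a step of the method used by Abedelfatah \cite{Ab} for the Eisenbud--Green--Harris conjecture. One cuts an ideal generated by products of linear forms by the linear factors of one of its elements. Each section is an ideal of the same kind in fewer variables. To prove Theorem \ref{main} we add up orthogonal projections. Reduction modulo a linear factor gives the estimate (Lemma \ref{stable}) that allows us to put the factors in the isotropic position of Barthe and Forster \cite{Ba,Fo}. Rescaling followed by a trace inequality was used for Sylvester--Gallai problems in \cite{BDWY,DSW} and for Hirzebruch's inequality in \cite{dBP}. The new point is to apply the trace inequality to each class separately as well. The resulting bound is exact for the Hesse configuration.

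\section{Preliminaries and notations}
Let $S=\CC[x_1,\dots,x_n]$. A form of positive degree is \emph{completely reducible} if it is a product of linear forms. As in \cite{Ab}, an ideal generated by such forms is \emph{totally reducible}. A \emph{pencil} is a subspace of $S_d$, $d\geq1$, spanned by two coprime forms. Members of a pencil and linear factors of a form are counted up to nonzero scalars.

Let $Q_1,\dots,Q_k$ be pairwise coprime completely reducible forms. The set $A_i$ of linear factors of $Q_i$ is called the $i$-th \emph{class}, and $m(\ell)$ is the multiplicity of $\ell\in A_i$ in $Q_i$. We put $A=A_1\cup\dots\cup A_k$ and $V=\Span A$, and call $r=\dim V$ the \emph{rank}. Thus $A$ defines an essential arrangement in $\PP^{r-1}$. For a subspace $U\subseteq V$ let
$$Q_i^U=\prod_{\ell\in A_i\cap U}\ell^{m(\ell)},\qquad d_i(U)=\deg Q_i^U,\qquad m(U)=\sum_{\ell\in A\cap U}m(\ell).$$
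We say that $U$ is \emph{mixed} if it meets at least two classes. A mixed subspace of dimension two is a \emph{base plane}. When $r=3$, the base planes correspond to the points of $\PP^2$ where lines of different classes meet.

The \emph{rank of a pencil} is the least dimension of a subspace $U\subseteq S_1$ such that $\Sym U$ contains the pencil. The linear factors of a nonzero element of $\Sym U$ lie in $U$. So this is also the rank of any two or more completely reducible members of the pencil.

Let $x,y,z,w$ be independent linear forms and let $\omega$ be a primitive cube root of unity. The \emph{Hesse net} consists of the four cubics
\begin{equation}\label{H}
xyz,\qquad x^3+y^3+z^3-3\omega^cxyz=\prod_{i=0}^2(x+\omega^iy+\omega^{c-i}z)\quad(c=0,1,2).
\end{equation}
They lie in a pencil of rank $3$. For $q\geq2$, the \emph{net of type $G(q,q,4)$} consists of
\begin{equation}\label{T}
(x^q-y^q)(z^q-w^q),\qquad(x^q-z^q)(y^q-w^q),\qquad(x^q-w^q)(y^q-z^q).
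\end{equation}
The second form is the sum of the other two, so they lie in a pencil of rank $4$.

Suppose that $V$ has a Hermitian inner product $(\ ,\ )$. We denote by $\pi_U$ the orthogonal projection onto a subspace $U$, and write $\pi_u$ for $\pi_{\CC u}$. For unit vectors, $\tr(\pi_u\pi_v)=|(u,v)|^2\leq1$, with equality only if $u$ and $v$ are proportional. The \emph{reflection} in $u$ is $s_u=\Id-2\pi_u$. The self-adjoint operators form a real vector space of dimension $r^2$, with scalar product $\tr(PP')$ and norm $\|P\|$. We will use two facts about a basis $u_1,\dots,u_r$ of unit vectors.
\begin{itemize}
\item If $\sum_a\pi_{u_a}=\Id$, then the basis is orthonormal, since the matrix with columns $u_a$ is unitary.
\item The operators $v\mapsto(v,u_b)u_a$ form a basis of $\mathrm{End}(V)$. If $u=\sum_a c_au_a$ is a unit vector, then the $(a,b)$-coordinate of $\pi_u$ in this basis is $c_a\overline{c_b}$.
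\end{itemize}

\section{The main results}

\begin{defn}\label{def}
Let $k\geq3$. Pairwise coprime completely reducible forms $Q_1,\dots,Q_k$ form a \emph{$k$-multinet} if for every base plane $X$ the number $n_X=d_i(X)$ does not depend on $i$. A \emph{net} is a multinet with $n_X=1$ for all $X$.
\end{defn}

These are the weak multinets of \cite{FY}. The multinets of that paper satisfy an additional connectivity condition, which we do not need. The next lemma is essentially contained in \cite{FY}. It describes multinets by the sections of the totally reducible ideal $\langle Q_1,\dots,Q_k\rangle$.

\begin{lem}\label{section}
Let $Q_1,\dots,Q_k$, $k\geq3$, be pairwise coprime completely reducible forms. They form a multinet if and only if, for every $i$ and every $\ell\in A_i$, the images in $S/\langle\ell\rangle$ of the forms $Q_j$, $j\neq i$, are proportional. In particular, the forms of a multinet have the same degree, and any $k\geq3$ distinct completely reducible members of a pencil form a multinet.
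\end{lem}

\begin{proof}
Let $\ell\in A_i$. For a base plane $X$ containing $\ell$, let $\ell_X$ be a generator of $X/\CC\ell$. The forms $\ell_X$ are pairwise non-proportional, and for $j\neq i$ the image of $Q_j$ is a nonzero scalar multiple of $\prod_{X\ni\ell}\ell_X^{d_j(X)}$. By unique factorization, the condition of the lemma says that $d_j(X)=d_h(X)$ whenever the base plane $X$ meets a class $A_i$ with $i\neq j,h$. This holds in a multinet. Conversely, it implies that a base plane meets every class, and then, since $k\geq3$, that all the $d_j(X)$ are equal.

To compare $\deg Q_j$ and $\deg Q_h$, cut by a factor of a third form. Finally, distinct members of a pencil are coprime, and the image of the pencil modulo a factor of one member has dimension one.
\end{proof}

\begin{lem}\label{stable}
Let $Q_1,\dots,Q_k$ be a multinet of degree $d$ and rank $r$. Then
$$m(U)<\frac{kd}{r}\dim U$$
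for every subspace $U$ with $0\neq U\subsetneq V$.
\end{lem}

\begin{proof}
A mixed subspace $U$ contains a base plane, so it meets every class. The forms $Q_1^U,\dots,Q_k^U$ satisfy Definition \ref{def}. Hence they have a common degree $d(U)$.

\medskip
\textbf{\emph{Claim:}} If $U$ is mixed, $\ell\in A\setminus U$ and $U'=U+\CC\ell$, then $d(U')\geq2d(U)$.

\smallskip
\emph{Proof of the claim:} We may assume that $\ell\in A_1$. Since $U$ embeds in $S_1/\CC\ell$, the images of $Q_2^U$ and $Q_3^U$ in $S/\langle\ell\rangle$ are coprime. They divide the images of $Q_2^{U'}$ and $Q_3^{U'}$ respectively, and these are nonzero and proportional by Lemma \ref{section}. So the image of $Q_2^UQ_3^U$ divides that of $Q_2^{U'}$, and the claim follows.

\medskip
We may assume that $U$ is spanned by elements of $A$. Let $s=\dim U$. Note that $2^{s-r}\leq s/r$ for $1\leq s<r$, and that the inequality is strict if $s\geq2$. If $U$ is mixed, then $s\geq2$, and applying the claim $r-s$ times gives
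$$m(U)=k\,d(U)\leq kd\,2^{s-r}<kds/r.$$
If $U$ meets only one class, choose $\ell$ in another class. Then $U+\CC\ell$ is mixed of dimension $s+1$, and
\[m(U)\leq d(U+\CC\ell)\leq d\,2^{s+1-r}\leq2ds/r<kds/r.\qedhere\]
\end{proof}

For nets, the claim is the familiar bound on the order of a subsquare of a Latin square. Similar doubling arguments appear in \cite{SS}. The following lemma is a form of the theorem of Barthe and Forster \cite{Ba,Fo}; we include a proof.

\begin{lem}\label{iso}
Let $A$ be a finite set of nonzero vectors in a complex vector space $V$ of dimension $r$, with positive weights $m(\ell)$ of sum $M$. Assume that $m(U)<M\dim U/r$ whenever $0\neq U\subsetneq V$. Then $V$ has a Hermitian inner product for which $\sum_{\ell\in A}m(\ell)\pi_\ell=\frac Mr\Id$.
\end{lem}

\begin{proof}
Start with any inner product and scale the elements of $A$ to length one. There is $\eta>0$ such that, for $1\leq s<r$, every subset of $A$ whose span has dimension at most $s$ has weight at most $Ms/r-\eta$. By compactness of the Grassmannians, there is $0<\varepsilon<1$ such that, for every subspace $U$, the elements of $A$ at distance less than $\varepsilon$ from $U$ span a space of dimension at most $\dim U$.

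For $g\in\mathrm{SL}(V)$ let $\Phi(g)=\sum_\ell m(\ell)\log\|g\ell\|$. Choose an orthonormal eigenbasis $v_1,\dots,v_r$ of $g^*g$, with eigenvalues $e^{2a_1}\geq\dots\geq e^{2a_r}$. Then $\sum_ja_j=0$. Put $U_j=\Span(v_{j+1},\dots,v_r)$, and let $j(\ell)$ be the least $j$ such that the distance from $\ell$ to $U_j$ is at least $\varepsilon$. We have
$$\log\|g\ell\|\geq\log\varepsilon+a_{j(\ell)}=\log\varepsilon+a_1-\sum_{1\leq j<j(\ell)}(a_j-a_{j+1}).$$
For $1\leq j<r$, the elements with $j(\ell)>j$ have total weight at most $M(r-j)/r-\eta$. Since $\sum_{j<r}(r-j)(a_j-a_{j+1})=ra_1$, we obtain
$$\Phi(g)\geq M\log\varepsilon+\eta(a_1-a_r)\geq M\log\varepsilon+\eta a_1.$$
The operator norm of $g$ is $e^{a_1}$. So the sublevel sets of $\Phi$ are compact, and $\Phi$ attains its minimum at some $g_0$.

Now use the inner product $(g_0u,g_0v)$. If $H$ is self-adjoint for it and has trace zero, then the derivative of $\Phi(g_0e^{\tau H})$ at $\tau=0$ is $\sum_\ell m(\ell)\tr(H\pi_\ell)$, and this vanishes. Hence $\sum_\ell m(\ell)\pi_\ell$ is a scalar operator. Its trace is $M$.
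\end{proof}

\begin{thm}\label{main}
If $Q_1,\dots,Q_k$ is a multinet of rank $r$, then
$$(k-2)(r-2)\leq2.$$
If equality holds, then up to scalars $Q_i=R_i^m$ for some net $R_1,\dots,R_k$ and some $m\geq1$, and $V$ has a Hermitian inner product such that
\begin{itemize}
\item[(a)] $\sum_{u\in A_i}\pi_u=\frac{|A_i|}{r}\Id$ for every $i$;
\item[(b)] $\sum_{u\in A\cap X}\pi_u=\frac k2\pi_X$ for every base plane $X$.
\end{itemize}
\end{thm}

\begin{proof}
Let $d$ be the degree. By Lemmas \ref{stable} and \ref{iso}, there is an inner product on $V$ with $\sum_\ell m(\ell)\pi_\ell=\frac{kd}{r}\Id$. For every $i$ and every base plane $X$, define
$$P_i=\frac1d\sum_{\ell\in A_i}m(\ell)\pi_\ell,\qquad P_{i,X}=\frac1{n_X}\sum_{\ell\in A_i\cap X}m(\ell)\pi_\ell.$$
These operators have trace one, and $\sum_iP_i=\frac kr\Id$. Also $\tr(P_{i,X}^2)$ is a weighted average of the numbers $\tr(\pi_\ell\pi_{\ell'})$ with $\ell,\ell'\in A_i\cap X$. So $\tr(P_{i,X}^2)\leq1$, with equality only if $|A_i\cap X|=1$.

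Let $i\neq j$ and cut by a factor $\ell$ of $Q_i$. As in Lemma \ref{section}, the base planes through $\ell$ partition $A_j$. Therefore
$$d=\sum_{X\ni\ell}n_X,\qquad dP_j=\sum_{X\ni\ell}n_XP_{j,X}.$$
Multiply the first equality by $m(\ell)$ and the second by $m(\ell)\pi_\ell$, and sum over all $\ell\in A_i$. We get
\begin{equation}\label{sum}
\sum_X\frac{n_X^2}{d^2}=1,\qquad P_iP_j=\sum_X\frac{n_X^2}{d^2}P_{i,X}P_{j,X}.
\end{equation}
We take traces and sum over the ordered pairs $i\neq j$. On the left side,
$$\sum_{i\neq j}\tr(P_iP_j)=\frac{k^2}{r}-\sum_i\tr(P_i^2)=\frac{k(k-1)}{r}-\sum_i\Big\|P_i-\frac1r\Id\Big\|^2.$$
For the right side, let $\sigma_X=\sum_iP_{i,X}$. Since $\tr(\sigma_X\pi_X)=k$ and $\tr\pi_X=2$, we have $\tr(\sigma_X^2)=\frac{k^2}2+\|\sigma_X-\frac k2\pi_X\|^2$. So
$$\sum_{i\neq j}\tr(P_{i,X}P_{j,X})=\tr(\sigma_X^2)-\sum_i\tr(P_{i,X}^2)=\frac{k(k-2)}2+D_X,$$
where
$$D_X=\Big\|\sigma_X-\frac k2\pi_X\Big\|^2+\sum_i\big(1-\tr(P_{i,X}^2)\big)\geq0.$$
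Substituting in \eqref{sum} gives
\begin{equation}\label{identity}
\frac{k}{2r}\big(2-(k-2)(r-2)\big)=\sum_i\Big\|P_i-\frac1r\Id\Big\|^2+\sum_X\frac{n_X^2}{d^2}D_X.
\end{equation}
The right side is nonnegative, which proves the inequality.

In the case of equality, every term on the right side vanishes. So every base plane $X$ contains exactly one element of each class, and this element has multiplicity $n_X$. Any two elements of different classes span a base plane, so all the multiplicities are equal to one number $m$. Thus the forms $R_i=\prod_{u\in A_i}u$ form a net. The equalities $P_i=\frac1r\Id$ and $\sigma_X=\frac k2\pi_X$ are (a) and (b).
\end{proof}

In particular, no multinet has rank greater than $4$. Equality holds for $(k,r)=(4,3)$ and for $(k,r)=(3,4)$. In both cases we use the dimension count that bounds the number of mutually unbiased bases \cite{WF}.

\begin{lem}\label{count}
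Assume that condition \emph{(a)} of Theorem \ref{main} holds, and that $\tr(\pi_u\pi_v)=1/r$ whenever $u$ and $v$ are in different classes. Let $E_i$ be the real span of $\{\pi_u:u\in A_i\}$. Then $\sum_i(\dim E_i-1)\leq r^2-1$.
\end{lem}

\begin{proof}
By (a), $\Id\in E_i$. So the operators $\pi_u-\frac1r\Id$, $u\in A_i$, span a space of dimension $\dim E_i-1$ of self-adjoint operators of trace zero. By the second assumption, these $k$ spaces are mutually orthogonal.
\end{proof}

The following theorem proves Yuzvinsky's conjecture.

\begin{thm}\label{hesse}
Let $Q_1,\dots,Q_k$ be a multinet of rank $r\geq3$ with $k\geq4$. Then $k=4$, $r=3$, and up to scalars and order the $Q_i$ are the $m$-th powers of the forms \eqref{H}, for some $m\geq1$ and some basis $x,y,z$ of $V$.
\end{thm}

\begin{proof}
By Theorem \ref{main}, we have $k=4$ and $r=3$, and we may assume that $Q_1,\dots,Q_4$ is a net of degree $d$ satisfying (a) and (b). We work in $\Sym V$. The plane curves $Q_1=0$ and $Q_2=0$ meet transversally in $d^2$ points, and $Q_3$ and $Q_4$ vanish at all of them. By Max Noether's theorem, $Q_3$ and $Q_4$ belong to the pencil $\Pi$ spanned by $Q_1$ and $Q_2$.

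\medskip
\textbf{\emph{Claim:}} If $u$ and $v$ are in different classes, then $\tr(\pi_u\pi_v)=1/3$.

\smallskip
\emph{Proof of the claim:} Let $X$ be a base plane, let $\ell_i$ be the element of $A_i\cap X$, and let $p\in V^*$ be a nonzero point at which $X$ vanishes. The differential of $Q_i$ at $p$ is $(Q_i/\ell_i)(p)\,\ell_i\neq0$. So taking the differential at $p$ is an isomorphism $\Pi\to X$ which sends $\CC Q_i$ to $\CC\ell_i$. Let $h_X$ be the inner product on $\Pi$ pulled back from $X$. By (b), the $h_X$-orthogonal projections onto the four lines $\CC Q_i$ add up to $2\Id$.

Let $Y$ be another base plane. After scaling $h_Y$, we can choose a basis of $\Pi$ that is orthonormal for $h_X$ and orthogonal for $h_Y$, with squared $h_Y$-lengths $\lambda$ and $1$. Let $(a_i,b_i)$ be the coordinates of $Q_i$. The first diagonal entries of the two sums of projections give
$$\sum_{i=1}^4\frac{\lambda|a_i|^2}{\lambda|a_i|^2+|b_i|^2}=2=\sum_{i=1}^4\frac{|a_i|^2}{|a_i|^2+|b_i|^2}.$$
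The four lines are distinct, so $a_ib_i\neq0$ for some $i$, and the left side is strictly increasing in $\lambda$. Hence $\lambda=1$. Thus all the $h_X$ are proportional, and for $i\neq j$ the number $\tr(\pi_u\pi_v)$ is constant on $A_i\times A_j$. By (a), its average is $\tr(\frac19\Id)=\frac13$. This proves the claim.

\medskip
By (a), every class contains a basis of $V$. The three corresponding projections are independent, so $\dim E_i\geq3$. Lemma \ref{count} gives $\sum_{i=1}^4(\dim E_i-1)\leq8$, hence $\dim E_i=3$ for all $i$. The projection onto a fourth element of $A_i$ would have a nonzero off-diagonal coordinate with respect to the chosen basis, and would give $\dim E_i\geq4$. Therefore $d=3$, and by (a) every class is an orthogonal basis.

Write $A_1=\{x,y,z\}$ with $x,y,z$ orthonormal. By the claim, each of the other nine forms can be written as $x+ay+bz$ with $|a|=|b|=1$. Multiplying $y$ and $z$ by scalars of modulus one, we may assume that $x+y+z\in A_2$. The other two elements of $A_2$ satisfy $1+a+b=0$, so they are $x+\omega y+\omega^2z$ and $x+\omega^2y+\omega z$. If $x+ay+bz\in A_3\cup A_4$, then the claim gives
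$$3=|1+a\omega^j+b\omega^{2j}|^2=3+2\,\mathrm{Re}\big((a+\overline ab+\overline b)\omega^j\big)\qquad(j=0,1,2).$$
So $a$, $\overline ab$, $\overline b$ have sum zero. They have modulus one and product one, hence they are the three cube roots of unity. It follows that $A\setminus A_1$ consists of the nine forms $x+\omega^iy+\omega^jz$. Two distinct such forms are orthogonal exactly when they have the same value of $i+j$ modulo $3$. So the classes are those of \eqref{H}.
\end{proof}

\begin{thm}\label{tetra}
Let $Q_1,\dots,Q_k$ be a multinet of rank $r\geq4$. Then $k=3$, $r=4$, and up to scalars and order the $Q_i$ are the $m$-th powers of the forms \eqref{T}, for some $m\geq1$, some $q\geq2$ and some basis $x,y,z,w$ of $V$.
\end{thm}

\begin{proof}
By Theorem \ref{main}, we have $k=3$ and $r=4$, and we may assume that $Q_1,Q_2,Q_3$ is a net of degree $d$ satisfying (a) and (b).

\medskip
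\textbf{\emph{Claim 1:}} If $u,v,v'$ are the three elements of $A$ in a base plane, then $\tr(\pi_u\pi_v)=1/4$, and $s_u$ interchanges $v$ and $v'$ up to scalars. Moreover, $s_u$ permutes the class of $u$.

\smallskip
\emph{Proof of the claim:} By (b), $\tr(\pi_u\pi_v)+\tr(\pi_u\pi_{v'})=1/2$, and the same holds after permuting $u,v,v'$. So the three traces are equal to $1/4$. In a suitable orthonormal basis of the plane we have, up to scalars, $u=(1,0)$, $v=\frac12(1,\sqrt3)$ and $v'=\frac12(1,\zeta\sqrt3)$ with $|\zeta|=1$. The off-diagonal entry in (b) gives $\zeta=-1$. This proves the first assertion.

Say $u\in A_1$. Then $s_u$ interchanges $A_2$ and $A_3$. Every $u'\in A_1$ is of the form $s_{v_2}v_3$ with $v_2\in A_2$ and $v_3\in A_3$. So $s_uu'=s_{s_uv_2}(s_uv_3)$ is the reflection of an element of $A_2$ in an element of $A_3$, and it belongs to $A_1$.

\medskip
By Lemma \ref{count}, $\sum_{i=1}^3(\dim E_i-1)\leq15$. So we may assume that $\dim E_1\leq6$.

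\medskip
\textbf{\emph{Claim 2:}} There is a subspace $L$ of dimension two with $A_1\subseteq L\cup L^\perp$.

\smallskip
\emph{Proof of the claim:} Join two elements of $A_1$ if they are not orthogonal, and suppose that this graph is connected. By (a), $A_1$ spans $V$. If $U$ is a nonzero proper subspace spanned by elements of $A_1$, then some element of $A_1\setminus U$ is not orthogonal to $U$. So we can choose successively a basis $u_1,\dots,u_4$ in $A_1$ such that each $u_b$, $b\geq2$, is not orthogonal to some $u_{a(b)}$ with $a(b)<b$. By Claim 1, $s_{u_{a(b)}}u_b\in A_1$, and this vector has nonzero coordinates exactly in the positions $a(b)$ and $b$. The three pairs $\{a(b),b\}$ are distinct. So the projections onto these three vectors and onto $u_1,\dots,u_4$ are independent, contrary to $\dim E_1\leq6$.

Hence the graph is not connected, and $A_1\subseteq L\cup L^\perp$ for some $L$ of dimension one or two. By (a), $|A_1\cap L|=\frac d4\dim L$. If $\dim L=1$, then $d=4$ and $A_1$ is an orthogonal basis. In that case we replace $L$ by the span of two elements of $A_1$. This proves the claim.

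\medskip
By (a), each of $L$ and $L^\perp$ is spanned by the $q=d/2$ elements of $A_1$ that it contains, so $q\geq2$. Also $\sum_{u\in A_1\cap L}\pi_u=\frac q2\pi_L$. For a unit vector $v\in A_2$, Claim 1 now gives $\frac q4=\frac q2\|\pi_Lv\|^2$. Fix such a $v$. Then there are orthonormal bases $x,y$ of $L$ and $z,w$ of $L^\perp$ with $v=(x-z)/\sqrt2$. Since $\tr(\pi_u\pi_v)=1/4$ for all $u\in A_1$, we have
$$A_1=\{x-\zeta y:\zeta\in Z\}\cup\{z-\xi w:\xi\in Z'\},$$
where $Z$ and $Z'$ are sets of $q$ points on the unit circle. Rescaling $y$ and $w$, we may assume that both sets contain $1$.

The reflection in $x-\zeta y$ interchanges $x$ and $\zeta y$. So by Claim 1, $\zeta^2/\zeta'\in Z$ for all $\zeta,\zeta'\in Z$. Applying this repeatedly to two closest points of $Z$, we see that $Z$ is a regular polygon. Thus $Z$, and likewise $Z'$, is the set of $q$-th roots of unity. Finally, by Claim 1,
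\begin{align*}
A_3&=\{s_uv:u\in A_1\}=\{\zeta y-z,\ x-\zeta w:\zeta^q=1\},\\
A_2&=s_{x-y}A_3=\{\zeta x-z,\ y-\zeta w:\zeta^q=1\}.
\end{align*}
These are the classes of \eqref{T}.
\end{proof}

\begin{cor}\label{pencil}
Let $\Pi$ be a pencil of rank $r\geq3$.
\begin{enumerate}
\item If $r=3$, then $\Pi$ has at most four completely reducible members. If it has four, they form the Hesse net.
\item If $r=4$, then $\Pi$ has at most three completely reducible members. If it has three, they form a net of type $G(q,q,4)$.
\item If $r\geq5$, then $\Pi$ has at most two completely reducible members.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{section} and Theorems \ref{hesse} and \ref{tetra}, we only need to show that $m=1$. Three forms of \eqref{H} or \eqref{T} satisfy $R_3=\alpha R_1+\beta R_2$ with $\alpha\beta\neq0$, and $R_1,R_2$ are algebraically independent. So for $m\geq2$ the form $R_3^m$ is not in the span of $R_1^m$ and $R_2^m$.
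\end{proof}

\begin{rem}
All three bounds are attained, the last one by the pencil spanned by $x_1^{r-1}$ and $x_2\cdots x_r$. By the Lefschetz principle, the corollary holds over every algebraically closed field of characteristic zero. It fails in characteristic $p$, where the pencil spanned by $x^q-xz^{q-1}$ and $y^q-yz^{q-1}$, with $q$ a power of $p$, has at least $q+1$ completely reducible members.
\end{rem}

We now pass from pencils to regular sequences of any length.

\begin{thm}\label{ci}
Let $I\subseteq S$ be an ideal of height $t\geq2$. Let $Q_1,\dots,Q_k$ be completely reducible forms of the same degree, any $t$ of which generate $I$, and let $r$ be their rank. Assume that $k>t$ and $r>t$. Then either $k=r=t+1$, or $t=2$ and the $Q_i$ form the Hesse net or a net of type $G(q,q,4)$.
\end{thm}

\begin{proof}
For $t=2$ this is Corollary \ref{pencil}. Let $t\geq3$. Any $t$ of the $Q_i$ form a regular sequence. Their factors span $V$, because the other $Q_i$ are linear combinations of them. Let $\ell\in A_i$. The image of $I$ in $S/\langle\ell\rangle$ is a totally reducible ideal of height $t-1$, generated by the images of any $t-1$ of the forms $Q_j$, $j\neq i$. These $k-1$ images have rank $r-1$. So the section by $\ell$ satisfies the assumptions, with $(t-1,k-1,r-1)$ in place of $(t,k,r)$. By induction on $t$, it is enough to exclude the triples $(3,5,4)$ and $(3,4,5)$. In both cases, any three factors from three different classes are independent, since they generate an ideal containing $I$.

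\medskip
Assume that $(t,k,r)=(3,5,4)$. Every section is a Hesse net, so every class has three elements. Let $Y$ be the span of a triple $(\ell_1,\ell_2,\ell_3)\in A_1\times A_2\times A_3$. The sections by $\ell_1$ and by $\ell_2$ show that $Y$ contains exactly one element of each class. We obtain $27$ distinct words in $A_1\times\dots\times A_5$. Any three entries of a word span the corresponding $Y$, so two distinct words differ in at least three places. The Hamming balls of radius one around them are then disjoint. This gives $27\cdot11\leq3^5$, a contradiction.

\medskip
Assume that $(t,k,r)=(3,4,5)$. Every section is a net of type $G(q,q,4)$. We see from \eqref{T} that in such a net each class spans the whole space and lies in the union of two subspaces of dimension two. We also see that a proper subspace spanned by elements of one class meets no other class.

Fix $\ell\in A_4$ and write $A_1=B\cup B'$, where each of $B$ and $B'$ spans a subspace of dimension two modulo $\ell$. Suppose that $\dim\Span B=3$. Then $\ell\in\Span B$. An element $\ell'\in A_2$ is not in $\Span B$, as the section by $\ell$ shows. So in the section by $\ell'$, the image of $\Span B$ is a proper subspace, spanned by elements of the first class and containing the image of $\ell$. This is impossible. Hence $B$, and likewise $B'$, spans a space of dimension two. It follows that $H=\Span A_1$ has dimension four, and that it maps isomorphically onto $V/\CC\ell$ for every $\ell\in A\setminus A_1$.

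Fix $u\in A_1$. There is at most one map $s(v)=v-\varphi(v)u$, with $\varphi\in H^*$ and $\varphi(u)=2$, that permutes $A_1$ up to scalars. Indeed, the product of two such maps is $v\mapsto v+\psi(v)u$, where $\psi$ is the difference of the two functionals. Some power $v\mapsto v+N\psi(v)u$, $N\geq1$, of this product fixes every element of $A_1$ up to a scalar. So $\psi$ vanishes on $A_1$, and $\psi=0$. Therefore the reflections in $u$ that Claim 1 in the proof of Theorem \ref{tetra} provides in the various sections all induce the same map $s$ on $H$.

Choose $\ell_2\in A_2$ and $\ell_4\in A_4$. The section by $\ell_4$ gives an element $\ell_3\in A_3$ in $\Span(u,\ell_2,\ell_4)$. The forms $\ell_2,\ell_3,\ell_4$ are independent and lie outside $H$, so the three lines $L_{ij}=H\cap\Span(\ell_i,\ell_j)$ are distinct. The section by $\ell_4$ gives $s(L_{24})=L_{34}$, and the section by $\ell_2$ gives $s(L_{24})=L_{23}$. This is a contradiction.
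\end{proof}

The case $k=r=t+1$ occurs for every $t\geq2$ and every degree $d\geq2$: take the forms $x_i^d-x_{i+1}^d$, with indices modulo $t+1$.

Let $M$ be the complement of a central hyperplane arrangement in $\CC^n$. Its \emph{first resonance variety} consists of $0$ and the classes $a\in H^1(M,\CC)$ such that $a\cup b=0$ for some $b\notin\CC a$. By \cite{LY,FY}, every nonzero irreducible component is the $(k-1)$-dimensional span of the classes $d\log(Q_i/Q_1)$, for some $k$-multinet whose factors define hyperplanes of the arrangement. (This is stated there for line arrangements, and a general plane section gives the general case.) These hyperplanes form the \emph{support} of the component, and the component is \emph{local} if its support has rank two.

\begin{cor}
Every non-local component of the first resonance variety of a complex hyperplane arrangement is of one of the following kinds:
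\begin{enumerate}
\item it has dimension two, and its support has rank three;
\item it has dimension two, and its support is an arrangement of type $G(q,q,4)$;
\item it has dimension three, and its support is the Hesse arrangement of twelve hyperplanes.
\end{enumerate}
\end{cor}

\begin{proof}
The corresponding multinet has $k\geq3$ and $r\geq3$. If $(k,r)\neq(3,3)$, apply Theorem \ref{hesse} or Theorem \ref{tetra}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} A. Abedelfatah, \emph{Hilbert functions of monomial ideals containing a regular sequence}, arXiv preprint (2013); Israel J. Math. 214 (2016).
\bibitem{BDWY} B. Barak, Z. Dvir, A. Wigderson and A. Yehudayoff, \emph{Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes}, Proc. 43rd ACM STOC (2011), 519--528.
\bibitem{Ba} F. Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. 134 (1998).
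\bibitem{BY} J. Bartz and S. Yuzvinsky, \emph{Multinets in $\PP^2$}, in: Bridging Algebra, Geometry, and Topology, Springer (2014).
\bibitem{BK} A. Bassa and A. \"O. Ki\c{s}isel, \emph{The only complex 4-net is the Hesse configuration}, arXiv preprint (2020).
\bibitem{BKN} N. Bogya, G. Korchm\'aros and G. P. Nagy, \emph{Classification of $k$-nets}, European J. Combin. 48 (2015).
\bibitem{dBP} M. de Borbon and D. Panov, \emph{The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, arXiv preprint (2025).
\bibitem{DMWZ} C. Dunn, M. Miller, M. Wakefield and S. Zwicknagl, \emph{Equivalence classes of Latin squares and nets in $\CC\PP^2$}, Ann. Fac. Sci. Toulouse Math. 23 (2014).
\bibitem{DSW} Z. Dvir, S. Saraf and A. Wigderson, \emph{Improved rank bounds for design matrices and a new proof of Kelly's theorem}, Forum Math. Sigma 2 (2014), e4.
\bibitem{FY} M. Falk and S. Yuzvinsky, \emph{Multinets, resonance varieties, and pencils of plane curves}, Compos. Math. 143 (2007).
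\bibitem{Fo} J. Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. 65 (2002).
\bibitem{LY} A. Libgober and S. Yuzvinsky, \emph{Cohomology of the Orlik--Solomon algebras and local systems}, Compos. Math. 121 (2000).
\bibitem{PY} J. V. Pereira and S. Yuzvinsky, \emph{Completely reducible hypersurfaces in a pencil}, Adv. Math. 219 (2008).
\bibitem{SS} N. Saxena and C. Seshadhri, \emph{An almost optimal rank bound for depth-3 identities}, SIAM J. Comput. 40 (2011).
\bibitem{St} J. Stipins, \emph{On finite $k$-nets in the complex projective plane}, Ph.D. thesis, University of Michigan (2007).
\bibitem{WF} W. K. Wootters and B. D. Fields, \emph{Optimal state-determination by mutually unbiased measurements}, Ann. Physics 191 (1989).
\bibitem{Y09} S. Yuzvinsky, \emph{A new bound on the number of special fibers in a pencil of curves}, Proc. Amer. Math. Soc. 137 (2009).
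\bibitem{Y12} S. Yuzvinsky, \emph{Resonance varieties of arrangement complements}, in: Arrangements of Hyperplanes (Sapporo 2009), Adv. Stud. Pure Math. 62 (2012).
\end{thebibliography}
\end{document}
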